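\documentclass[12pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\erfc}{\operatorname{erfc}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[The Largest Sections of the Cube]{The Largest Lower Dimensional Central Sections of the Cube}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The cube slicing problem asks for the largest volume of a $k$-dimensional central section of the unit cube in $\R^n$. Ball found this volume when $k$ divides $n$ or $n\le 2k$, and Ivanov and Tsiutsiurupa found it for $k=2$. We solve the problem for all $n$ and $k$. If $n=mk+r$, $0\le r<k$, the maximum equals $m^{(k-r)/2}(m+1)^{r/2}$. For $n\ge 2k$ we also describe all extremal subspaces. As a consequence, we determine when the cube and a ball form a counterexample to the lower dimensional Busemann-Petty problem. The proof combines a dimension-free estimate of the deficit in the Brascamp-Lieb inequality with an extremal problem in which the dimension of the cube is allowed to vary.
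\end{abstract}

\maketitle

\section{Introduction}

Let $Q^n=[-1/2,1/2]^n$, and let $G_{n,k}$ be the set of $k$-dimensional linear subspaces of $\R^n$.

\medskip
\noindent{\bf Question:} Given $1\le k\le n$, what is the value of
\[
\M(n,k)=\max_{\xi\in G_{n,k}}\vol_k(Q^n\cap\xi)\ ?
\]

This question is closely tied to the lower dimensional Busemann-Petty problem, which asks whether origin-symmetric convex bodies $K,L\subset\R^n$ must satisfy
\begin{equation}\label{bp}
\vol_k(K\cap\xi)\le\vol_k(L\cap\xi)\ \ \forall\xi\in G_{n,k}
\ \Longrightarrow\ \vol_n(K)\le\vol_n(L).
\end{equation}
The implication fails for $4\le k<n$; see \cite{BZ}, \cite{RZ}. For $k=2,3$ it was known under symmetry assumptions (see Rubin \cite{R} and the references there), and it was recently proved in general by Lin, Liu, and Xiong \cite{LLX}. The best known counterexample is due to Ball \cite{B2}: for $k=n-1$ and $n\ge10$, take a cube and a ball. It rests on his theorem $\M(n,n-1)=\sqrt2$ \cite{B1}. To compare these two bodies by sections of other dimensions, one has to know $\M(n,k)$.

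The smallest section of $Q^n$ has volume $1$ for every $k$ \cite{V}. For the largest one, Ball \cite{B3} proved in 1989 that
\begin{equation}\label{ball}
\M(n,k)\le (n/k)^{k/2},\qquad \M(n,k)\le 2^{(n-k)/2}.
\end{equation}
The first bound is attained if $k$ divides $n$, and the second if $n\le 2k$. The case $k=2$ was settled by Ivanov and Tsiutsiurupa \cite{IT}, who state the conjecture that a largest section is always a box. To our knowledge the remaining cases, beginning with $\M(7,3)$, have been open; see also the survey \cite{NT}.

\medskip
\noindent{\bf Main results.} Split $\{1,\dots,n\}$ into $k$ blocks $B_1,\dots,B_k$ whose sizes differ by at most one, and choose signs $\varepsilon_j=\pm1$. We call the span of the $k$ vectors $\sum_{j\in B_l}\varepsilon_je_j$ a {\it balanced block subspace}. It cuts $Q^n$ in a box with edges $|B_l|^{1/2}$.

\begin{theorem}\label{main}
Let $1\le k\le n$ and $n=mk+r$, where $m,r$ are integers and $0\le r<k$. Then
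\[
\M(n,k)=m^{(k-r)/2}(m+1)^{r/2}.
\]
The maximum is attained by the balanced block subspaces. If $n\ge2k$, it is attained by no other subspace.
\end{theorem}

For $s\in[m,m+1]$ put
\begin{equation}\label{Delta}
\Delta(s)=\frac12\Big[\log\frac sm-(s-m)\log\Big(1+\frac1m\Big)\Big].
\end{equation}
This function vanishes at the integers and is positive elsewhere. The theorem can be written as
\begin{equation}\label{gain}
\M(n,k)=(n/k)^{k/2}\,e^{-k\Delta(n/k)}.
\end{equation}

\begin{corollary}\label{corbp}
Let $1\le k<n$, and let $b_j$ be the volume of the unit ball of $\R^j$. The implication \eqref{bp} fails for $K=Q^n$ and some Euclidean ball $L$ if and only if
\[
m^{k-r}(m+1)^r<b_k^2\,b_n^{-2k/n}.
\]
This never happens when $k$ divides $n$. If $k\to\infty$ and $n/k$ tends to a non-integer $s$, it happens for all large $k$, and one can take $\vol_n(L)=e^{-(\Delta(s)+o(1))n}$.
\end{corollary}

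\begin{corollary}\label{cormarg}
If $f_1,\dots,f_n$ are probability densities on $\R$ bounded by $1$, then the integral of $\prod_jf_j(x_j)$ over any $k$-dimensional affine subspace of $\R^n$ is at most $m^{(k-r)/2}(m+1)^{r/2}$. This constant is the best possible.
\end{corollary}

Corollary \ref{cormarg} gives the optimal bound for marginal densities of product measures. With the constants \eqref{ball} it is due to Livshyts, Paouris, and Pivovarov \cite{LPP}.

We add three remarks on the proof.

$1^0$. The case $m=1$ is the second inequality in \eqref{ball}, which we quote. We prove the theorem for $m\ge2$. By \eqref{gain}, the first bound in \eqref{ball} has to be improved by a factor that is exponential in $k$. Thus we need a stability estimate with explicit constants that do not depend on the dimension.

$2^0$. The transport map in Section 2 is the one used by Barthe \cite{Ba} to prove the Brascamp-Lieb inequality. Stability estimates based on this map, with dimension-dependent constants, appear in \cite{BH}. Perturbations of an extremal tight frame were used for the present problem in \cite{IT}. The main new ingredients are the determinant inequality of Lemma \ref{det} and the maximization over all $n$ at once. The latter allows us to delete, repeat, and merge vectors, and this controls the two-dimensional marginals of an extremal section.

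$3^0$. Every decimal below is obtained by evaluating an explicit expression at a given point. No computer search is involved.

Section 2 estimates the deficit in the first bound of \eqref{ball}. In Section 3 we introduce the extremal problem and study its solutions. Theorem \ref{main} is proved in Section 4, and the corollaries in Section 5.

\medskip
\noindent{\bf Notation:} Vectors are columns, $v'$ is the transpose of $v$, and $I$ is the identity matrix. We write
\[
J(M)=M+\frac1{4M},\qquad
W(t)=\begin{cases}t-1+e^{-t},&t>0,\\ 0,&t\le0.\end{cases}
\]
The function $J$ increases on $[1/2,\infty)$, and $W$ is convex and non-decreasing. For $0<u\le1$, the number $G(u)\ge0$ is defined by $\PP(|N|>G(u))=u$, where $N$ is a standard normal variable. We set $a(u)=G(u)^2/2$.

We often use the following form of Brunn's theorem. The image of Lebesgue measure on an origin-symmetric convex body under a linear surjection has a density, given by the volumes of the fibers, which is even, log-concave, and upper semicontinuous. In particular, it does not increase along rays from the origin. Densities are always understood in this version.

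\section{The Deficit in Ball's Inequality}

In this section $(v_i)$ is a finite family of non-zero, pairwise non-parallel vectors in $\R^k$, and $\mu_i$ are positive integers such that $\sum_i\mu_iv_iv_i'=I$. Put
\[
c_i=|v_i|^2,\quad s_i=\frac1{c_i},\quad p_i=\mu_ic_i,\quad
\omega_i=\frac{v_i}{|v_i|},\quad \pi_{ij}=p_j\ip{\omega_i}{\omega_j}^2 .
\]
Then
\begin{equation}\label{frame}
\sum_ip_i\omega_i\omega_i'=I,\qquad \sum_ip_i=k,\qquad \sum_{j\ne i}\pi_{ij}=1-p_i .
\end{equation}
Let $X$ be uniformly distributed in $K=\{x:|\ip{v_i}x|\le1\ \forall i\}$. Set $Y_i=\ip{v_i}X$ and $U_i=1-|Y_i|$, and let $q_i$ be the density of $|Y_i|$ on $[0,1]$. We are interested in
\[
D=\frac12\sum_ip_i\log s_i-\log\frac{\vol_k(K)}{2^k}.
\]
Ball's proof of the first bound in \eqref{ball} shows that $D\ge0$. We improve this estimate in two ways.

\begin{lemma}\label{det}
For any real numbers $a_i$,
\begin{equation}\label{detin}
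\log\det\Big(\sum_ip_ie^{a_i}\omega_i\omega_i'\Big)-\sum_ip_ia_i
\ \ge\ \sum_ip_i\sum_{j\ne i}\pi_{ij}W(a_i-a_j).
\end{equation}
\end{lemma}

\begin{proof}
Let $g(t)$ be the left side with every $a_i$ replaced by $\min(a_i,t)$. Then $g(t)=0$ for $t\le\min a_i$, and $g(t)$ is the left side of \eqref{detin} for $t\ge\max a_i$. The matrix in $g(t)$ equals $e^t(I-B)$, where
\[
B=\sum_jp_j(1-e^{a_j-t})_+\,\omega_j\omega_j',\qquad 0\le B<I.
\]
Since $(I-B)^{-1}\ge I+B$, for $t$ different from all $a_i$ we have
\[
g'(t)=\sum_{i:\,a_i>t}p_i\big(\ip{(I-B)^{-1}\omega_i}{\omega_i}-1\big)
\ge\sum_{i:\,a_i>t}p_i\sum_j\pi_{ij}(1-e^{a_j-t})_+ .
\]
Integration in $t$ gives \eqref{detin}.
\end{proof}

From now on, $a_i$ denotes the random variable $a(U_i)+\frac12\log c_i$, and
\[
E_{ij}=\E\,W(a_i-a_j),\qquad H_i=\int_0^1q_i\log q_i\,dy\ge0 .
\]

\begin{theorem}\label{deficit}
We have $\ D\ge\sum_ip_i\sum_{j\ne i}\pi_{ij}E_{ij}\ $ and $\ D\ge\sum_ip_iH_i$.
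\end{theorem}

\begin{proof}
Let $T(y)=\operatorname{sgn}(y)\,G(1-|y|)$ for $|y|<1$. Then $T'=\sqrt{\pi/2}\,e^{T^2/2}$. On the interior of $K$ consider the map
\[
\Psi(x)=\sum_ip_iT(\ip{v_i}x)\,\omega_i .
\]
Its differential at $X$ is $\sqrt{\pi/2}\sum_ip_ie^{a_i}\omega_i\omega_i'$. This matrix is positive definite, so $\Psi$ is injective. By \eqref{frame},
\[
|\Psi(X)|^2\le\sum_ip_iT(Y_i)^2=\sum_ip_i(2a_i+\log s_i).
\]
Let $Z$ be the left side of \eqref{detin}. Changing variables in the Gaussian integral, we get
\[
1\ge(2\pi)^{-k/2}\int_Ke^{-|\Psi|^2/2}\det(d\Psi)\,dx
\ge2^{-k}\vol_k(K)\prod_is_i^{-p_i/2}\ \E e^{Z}.
\]
Thus $D\ge\log\E e^Z\ge\E Z$, and Lemma \ref{det} yields the first inequality.

For the second one we use the geometric Brascamp-Lieb inequality \cite{B3}: under \eqref{frame},
\[
\int_{\R^k}\prod_ig_i(\ip{\omega_i}x)^{p_i}dx\le\prod_i\Big(\int_\R g_i\Big)^{p_i}
\]
for all integrable $g_i\ge0$. Take $g_i(t)=q_i(\sqrt{c_i}\,|t|)$, with $q_i=0$ outside $[0,1]$. This gives $\E\prod_iq_i(|Y_i|)^{p_i}\le e^D$, and Jensen's inequality completes the proof.
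\end{proof}

Two one-dimensional facts will help us to estimate $E_{ij}$.

\begin{lemma}\label{tail}
If $Y$ takes values in $[-1,1]$ and has a log-concave density $g\le M$, then $\PP(|Y|>1-t)\le J(M)\,t$ for $0\le t\le1$.
\end{lemma}

\begin{proof}
Clearly $M\ge1/2$. Let $F(y)=\PP(|Y|\le y)$. Log-concavity gives $F(y)\ge2y\sqrt{g(y)g(-y)}$. Hence, wherever $F(y)\le y$, we have $g(y)g(-y)\le1/4$, and so $g(y)+g(-y)\le J(M)$. Let $y_0$ be the least $y\ge1-t$ with $F(y)\ge y$. Then
\[
1-F(1-t)\le1-y_0+J(M)(y_0-1+t)\le J(M)\,t,
\]
because $J(M)\ge1$.
\end{proof}

\begin{lemma}\label{gauss}
{\rm(a)} If $0<u<t\le1/4$, then $a(u)-a(t)\ge\frac23\log(t/u)$.

{\rm(b)} Let $U,U^*$ be independent and uniform on $(0,1)$, and let $\kappa\ge0$. Then
\[
\E\,W\big(a(\delta U)-a(\delta U^*)-\kappa\big)\ge
\begin{cases}
0.1366\,(1-4\kappa/3),&0<\delta\le1,\\
0.182\,(1-1.2\,\kappa),&0<\delta\le0.317.
\end{cases}
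\]
\end{lemma}

\begin{proof}
With $G=G(u)$ we have
\[
-ua'(u)=Ge^{G^2/2}\int_G^\infty e^{-y^2/2}dy=\int_0^\infty e^{-y-y^2/(2G^2)}dy .
\]
This quantity increases with $G$, so it decreases with $u$. At $G=1.1$, where $u>0.27$, it exceeds $0.68$. This proves (a). It also shows that the expectation in (b) is a non-increasing function of $\delta$.

Fix $\delta$ and put $Z=a(\delta U)-a(\delta U^*)$. By convexity, $\E W(Z-\kappa)\ge\gamma-\kappa\gamma_1$, where $\gamma=\E W(Z)$ and $\gamma_1=\E W'(Z)$. Let $G=G(\delta)$ and $\phi(y)=\sqrt{2/\pi}\,e^{-y^2/2}$. Integrating against $\phi(y)\phi(z)$ over $y>z>G$, and using $(y^2-1)\phi=-(y\phi)'$, we find
\begin{align*}
2\delta^2\,\E Z_+&=\phi(G)^2-G\phi(G)\delta,\\
\delta^2\,\E\big[e^{-Z}1_{Z>0}\big]&=\int_G^\infty(y-G)\phi(y)^2dy
=\frac{\phi(G)^2}2-\frac{G\erfc G}{\sqrt\pi}.
\end{align*}
Here $\gamma_1=\frac12-\E[e^{-Z}1_{Z>0}]$ and $\gamma=\E Z_+-\gamma_1$. For $G=0$, that is $\delta=1$, this gives $\gamma=2/\pi-1/2>0.1366$ and $\gamma_1=1/2-1/\pi<4\gamma/3$. For $G=1$, that is $\delta=0.31731\ldots$, it gives $\gamma=0.18205\ldots$ and $\gamma_1=0.21840\ldots<1.2\,\gamma$.
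\end{proof}

\section{Extremal Systems of Vectors}

\subsection{Preliminaries}
Fix an integer $m\ge2$ and put
\[
\lambda=1+\frac1m,\qquad A=\Big(\frac{\lambda^m}m\Big)^{1/2}.
\]
A {\it system} is a finite sequence $V=(v_1,\dots,v_n)$ of vectors spanning $\R^k$. Its length $n$ is arbitrary. Let
\[
K(V)=\{x:|\ip{v_j}x|\le1\ \forall j\},\qquad S(V)=\sum_jv_jv_j',
\]
\[
\Phi(V)=\frac{\vol_k(K(V))^2\,\det S(V)}{4^k\,m^k\,\lambda^{n-mk}} .
\]
The functional $\Phi$ is invariant under $GL(k)$ and under sign changes of the vectors. We shall prove that $\Phi\le1$.

For each $k$, the functional $\Phi$ attains its maximum. Indeed, we may assume that $S(V)=I$. For fixed $n$, such systems form a compact set on which $\Phi$ is continuous. Moreover, any $k$ of the vectors have determinant at most $2^k/\vol_k(K(V))$ in absolute value. By the Cauchy-Binet formula, $\Phi(V)\le\binom nk m^{-k}\lambda^{mk-n}$, and this tends to $0$ as $n\to\infty$.

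Adding a new coordinate and $m$ copies of the new basis vector does not change $\Phi$. Therefore the maximum in dimension $k-1$ does not exceed the maximum in dimension $k$.

For the rest of this section and in Section 4, $V$ is a maximizer in $\R^k$ with $S(V)=I$, it has $n$ vectors, and $X$ is uniform in $K=K(V)$. If $V^*$ is a sequence of $n^*$ vectors in $\R^k$ and $K(V^*)\supset K\cap L$, then maximality gives
\begin{equation}\label{move}
\det S(V^*)\ \PP(X\in L)^2\le\lambda^{n^*-n}.
\end{equation}

\begin{lemma}\label{length}
All vectors $v,w$ of $V$ satisfy
\[
\frac1{m+1}\le|v|^2\le\frac1m,\qquad
\big||v|^2-|w|^2\big|\le|v|^2|w|^2-\ip vw^2 .
\]
\end{lemma}

\begin{proof}
Apply \eqref{move} with $L=\R^k$. Deleting $v$ gives $1-|v|^2\le1/\lambda$. Repeating $v$ gives $1+|v|^2\le\lambda$. Replacing $v$ by $w$ gives $(1-|v|^2)(1+|w|^2)+\ip vw^2\le1$, and the roles of $v$ and $w$ can be interchanged.
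\end{proof}

Thus parallel vectors of $V$ coincide up to sign. From now on, $(v_i)$ contains one vector from each class of parallel vectors, and $\mu_i$ is the size of the class. We use the notation of Section 2; note that $m\le s_i\le m+1$. For $i\ne j$ let
\[
h_{ij}=\operatorname{dist}(v_j,\R v_i),\qquad
\kappa_{ij}=\max\Big(0,\ \frac12\log\frac{c_j}{c_i}\Big).
\]
Then $0<h_{ij}^2\le1/m$, and Lemma \ref{length} gives
\begin{equation}\label{swap}
|c_i-c_j|\le c_ih_{ij}^2,\qquad
\kappa_{ij}\le\frac12\min\Big(\log(1+h_{ij}^2),\ \log\frac{s_i}m\Big).
\end{equation}
If $k=1$, there is only one class and $p_i=1$. In the rest of this section we assume $k\ge2$.

\subsection{Marginals}

\begin{lemma}\label{marg}
{\rm(a)} $q_i(1)\ge p_i$.

{\rm(b)} For $w\ne0$, the density of $\ip wX$ is at most $A/(2|w|)$.

{\rm(c)} For $i\ne j$, $0\le u<1$, and $0\le t\le1$,
\[
\PP(U_j<t\mid U_i=u)\le t\,J\Big(\frac A{2(1-u)h_{ij}\,q_i(1-u)}\Big).
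\]
\end{lemma}

\begin{proof}
(a) Replace all $\mu_i$ copies of $v_i$ by $v_i/(1-u)$. By \eqref{move},
\[
\PP(U_i<u)\ge1-\big(1-p_i+p_i(1-u)^{-2}\big)^{-1/2}=p_iu+O(u^2).
\]
Let $u\to0$ and use the upper semicontinuity of $q_i$.

(b) Let $|w|=1$, and let $V^*$ consist of the projections of all vectors of $V$ onto $w^\perp$. Then $K(V^*)=K\cap w^\perp$, and $S(V^*)$ is the identity on $w^\perp$. The inequality $\Phi(V^*)\le\Phi(V)$ reads $2\vol_{k-1}(K\cap w^\perp)\le A\vol_k(K)$. It remains to note that the density is largest at $0$.

(c) Let $\rho$ be the density of $(Y_i,Y_j)$, and let $y=1-u$. For $\beta\in\R$, the density of $Y_j-\beta Y_i$ at $0$ equals
\[
\int_\R\rho(z,\beta z)\,dz\ge2y\,\rho(y,\beta y).
\]
By (b), it is at most $A/(2|v_j-\beta v_i|)\le A/(2h_{ij})$. Hence $\rho(y,\cdot)\le A/(4yh_{ij})$. So, given $Y_i=y$, the variable $Y_j$ has a log-concave density bounded by $A/(2yh_{ij}q_i(y))$. Now apply Lemma \ref{tail}.
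\end{proof}

\subsection{Separation of the vectors}

\begin{lemma}\label{sep}
Let $i\ne j$ and $d=|v_i-v_j|$. If
\[
0<\sigma\le\min\Big(\frac13,\ \frac{c_i+c_j}2-\frac{d^2}4\Big),
\]
then $d\ge4\sigma^2/A$.
\end{lemma}

\begin{proof}
Put $v=(v_i+v_j)/2$, $w=(v_i-v_j)/2$, $Y=\ip vX$, and $Z=\ip wX$. Then $\sigma\le|v|^2\le1/m$ and $|Y|+|Z|\le1$. Let $0<y<1$, and apply Brunn's theorem to $K\cap\{|Z|\le1-y\}$. Together with Lemma \ref{marg}(b), it shows that the density of $Y$ at $y$ is at most
\[
\frac{\PP(|Z|\le1-y)}{2y}\le\frac{A(1-y)}{yd}.
\]
Therefore $\PP(|Y|>1-u)\le Au^2/((1-u)d)$ for $0<u<1$.

Suppose that $d<4\sigma^2/A$. Take $u=\sigma d/A$ and $z=u/(1-u)$. Then $u<4\sigma^2/\lambda^m\le16/81$, so $z<1/4$. Also
\[
\PP(|Y|>1-u)\le\sigma z,\qquad 2|w|^2<2\sigma u=\frac{2\sigma z}{1+z}.
\]
Replace one copy of $v_i$ and one copy of $v_j$ by two copies of $(1+z)v$. The new system has $S(V^*)=I-2ww'+2(2z+z^2)vv'$, whence
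\[
\det S(V^*)\ge(1-2|w|^2)\big(1+2(2z+z^2)|v|^2\big).
\]
By \eqref{move} with $L=\{|\ip vx|\le1-u\}$,
\[
\Pi(\sigma):=\Big(1-\frac{2\sigma z}{1+z}\Big)\big(1+2\sigma(2z+z^2)\big)(1-\sigma z)^2<1 .
\]
But for fixed $z<1/4$ the function $\log\Pi$ is concave on $[0,1/3]$, while
\[
\Pi(0)=1,\qquad \Pi(1/3)=1+\frac{z^2(9-27z-2z^2+2z^3)}{81(1+z)}\ge1 .
\]
This is a contradiction.
\end{proof}

\begin{corollary}\label{hbound}
Let $i\ne j$ and $h=h_{ij}$.

{\rm(a)} Let $m=2$. Then $h>0.3$. If $s_i\le11/4$, then $h>0.335$. If $s_i\le11/4$ and $c_j\ge c_i$, then $h>0.355$.

{\rm(b)} If $m\ge3$, then $J\big(A/(2h)\big)\le\frac{17}{32}(m+1)$.
\end{corollary}

\begin{proof}
Choose the sign of $v_j$ so that its projection onto $\R v_i$ is $bv_i$ with $b\ge0$. Then $c_j=b^2c_i+h^2$, and \eqref{swap} gives $0\le1-b^2\le(s_i+1)h^2$. Moreover, $d^2=|v_i-v_j|^2=h^2+(1-b)^2/s_i$. Suppose that $h\le h_0$ and $s_i\le s_0$, where $(s_0+1)h_0^2<1$, and put $b_0=(1-(s_0+1)h_0^2)^{1/2}$. Then $1-b\le(s_i+1)h_0^2/(1+b_0)$. Since $(s+1)^2/s$ increases for $s\ge1$, we obtain
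\[
d^2\le d_0^2:=h_0^2+(1-b_0)^2/s_0 .
\]

(a) Here $A^2=9/8$. Each row of the following table contradicts Lemma \ref{sep}.
\[
\begin{array}{c|c|c|c|c|c}
h_0&s_0&(c_i+c_j)/2\ge&d_0\le&\sigma&4\sigma^2/A\ge\\ \hline
0.3&3&1/3&0.322&0.307&0.355\\
0.335&11/4&23/66&0.365&0.315&0.374\\
0.355&11/4&4/11&0.392&0.325&0.398
\end{array}
\]

(b) Put $c=1/(m+1)\le1/4$. Since $\lambda^{m+1}\le(4/3)^4$, we have $A\le\frac{16}9\sqrt c$. Take $s_0=m+1$ and $h_0=1.8\,c^{3/2}$. Then $1-b_0^2\le4.05\,c^2$, so $1-b_0\le2.18\,c^2$ and $d_0^2\le3.54\,c^3$. We may take $\sigma=0.944\,c$, and then $4\sigma^2/A\ge2c^{3/2}>d_0$, a contradiction. Hence $h>h_0$, and so $1/2\le A/(2h)\le(m+1)/2$. Finally, $J((m+1)/2)\le\frac{17}{32}(m+1)$.
\end{proof}

\subsection{Lower bounds for $E_{ij}$}

\begin{lemma}\label{edge}
Let $i\ne j$ and $0<\delta\le1/J\big(A/(2p_ih_{ij})\big)$. Then
\begin{align}
E_{ij}&\ge0.1366\,p_i\delta\,(1-4\kappa_{ij}/3),\label{e1}\\
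E_{ij}&\ge0.182\,p_i\delta\,(1-1.2\,\kappa_{ij})\qquad\text{if }\delta\le0.317.\label{e2}
\end{align}
In particular, $E_{ij}>0$.
\end{lemma}

\begin{proof}
For $0<t<1$ apply Brunn's theorem to $K\cap\{|Y_j|\le1-t\}$, and then Lemma \ref{marg}(a),(c). For every $u\in(0,1)$ we get
\begin{align*}
q_i(1-u)\,\PP(U_j\ge t\mid U_i=u)&\ge q_i(1)\,\PP(U_j\ge t\mid U_i=0)\\
&\ge p_i(1-t/\delta)_+ .
\end{align*}
Hence every function $g(u,t)\ge0$ that is non-decreasing in $t$ satisfies
\[
\E\,g(U_i,U_j)\ge\frac{p_i}\delta\int_0^\delta\!\!\int_0^\delta g(u,t)\,dt\,du .
\]
Take $g(u,t)=W(a(u)-a(t)-\kappa_{ij})$, so that $W(a_i-a_j)\ge g(U_i,U_j)$, and apply Lemma \ref{gauss}(b).
\end{proof}

For small $p_i$ this bound is too weak. The next lemma replaces it. Its idea is that if $Y_i$ is rarely close to $\pm1$, then $H_i$ is large.

\begin{lemma}\label{entropy}
If $m\ge3$ and $i\ne j$, then $E_{ij}+H_i\ge0.072/(m+1)$.
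\end{lemma}

\begin{proof}
Put $\delta=0.8/(m+1)\le1/5$ and $\tau=e^{3\kappa_{ij}/2}\le(4/3)^{3/4}<5/4$. Let
\[
Z=\min(\delta,U_j/\tau),\qquad \Omega_u(t)=W\big(\tfrac23\log(t/u)\big).
\]
We have $\tau Z\le\min(U_j,1/4)$. If $U_i<Z$, then Lemma \ref{gauss}(a) gives
\[
a_i-a_j\ge a(U_i)-a(\tau Z)-\kappa_{ij}\ge\tfrac23\log(Z/U_i).
\]
Thus $W(a_i-a_j)\ge\Omega_{U_i}(Z)$ in all cases.

Let $u<t\le\delta$ and write $q=q_i(1-u)$. Since $q_i$ is non-increasing, $(1-u)q\le1$. Lemma \ref{marg}(c) and Corollary \ref{hbound}(b) now yield
\[
q\,\PP(Z<t\mid U_i=u)\le\frac{\tau t}{1-u}\,J\Big(\frac A{2h_{ij}}\Big)\le Ct,
\qquad C=0.831\,(m+1).
\]
Consequently,
\begin{align*}
E_{ij}&\ge\int_0^\delta q_i(1-u)\,\Omega_u(\delta)\,du
-C\int_0^\delta\!\!\int_u^\delta t\,\Omega_u'(t)\,dt\,du\\
&=\int_0^\delta q_i(1-u)\,\Omega_u(\delta)\,du-\frac2{15}\,C\delta^2,
\end{align*}
because $t\,\Omega_u'(t)=\frac23(1-(u/t)^{2/3})$.

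Next, $H_i=\int_0^1(q_i\log q_i-q_i+1)\,dy$, and the integrand is non-negative. For all $q>0$ and $F\in\R$ we have $qF+q\log q-q+1\ge1-e^{-F}$. If $F=\Omega_u(\delta)$ and $w=1-(u/\delta)^{2/3}$, then
\[
1-e^{-F}=1-(1-w)e^w\ge\frac{w^2}2+\frac{w^3}3+\frac{w^4}8 .
\]
The averages of $w^2,w^3,w^4$ over $0<u<\delta$ are $8/35$, $16/105$, and $128/1155$. Therefore
\[
E_{ij}+H_i\ge0.1789\,\delta-\frac2{15}\,C\delta^2\ge\frac{0.072}{m+1}.\qedhere
\]
\end{proof}

\section{Comparison of Volumes}

\subsection{Reduction to one class of vectors}
Let $\alpha=1$ if $m=2$, and $\alpha=2/3$ if $m\ge3$. Put
\[
R_i=\alpha\sum_{j\ne i}\pi_{ij}E_{ij}+(1-\alpha)H_i\ge0 .
\]
Since $k=\sum p_i$ and $n=\sum p_is_i$, the definition \eqref{Delta} and Theorem \ref{deficit} give
\begin{equation}\label{reduce}
\frac12\log\Phi(V)=\sum_ip_i\Delta(s_i)-D\le\sum_ip_i\big(\Delta(s_i)-R_i\big).
\end{equation}
If $p_i=1$, then $s_i=\mu_i$ is an integer and $\Delta(s_i)=0$. If $p_i<1$, then $\mu_i\le m$, and we shall show that
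\begin{equation}\label{goal}
R_i>\Delta(s_i).
\end{equation}
We fix such an index $i$, and write $p,c,s,\mu,h,\kappa$ for $p_i,c_i,s_i,\mu_i,h_{ij},\kappa_{ij}$. By \eqref{frame},
\begin{equation}\label{minj}
R_i\ge\alpha(1-p)\min_{j\ne i}E_{ij}+(1-\alpha)H_i .
\end{equation}

\subsection{The case $\mu=m$}

\begin{proposition}\label{p1}
Inequality \eqref{goal} holds if $\mu=m$ and $p<1$.
\end{proposition}

\begin{proof}
Write $s=m+\theta$, so that $p=m/s$ and $1-p=\theta/s$. If $\theta=1$, then $\Delta(s)=0<R_i$ by Lemma \ref{edge}. Assume that $0<\theta<1$.

The function $g(\theta)=2s\Delta(s)$ vanishes at $0$ and $1$, and $g''(\theta)=1/s-2\log\lambda$. By the integral formula for divided differences, $g(\theta)=-\frac12\theta(1-\theta)\,\E g''(\zeta)$, where $\zeta$ is a uniformly distributed convex combination of $0,\theta,1$. Since $\E\zeta=(1+\theta)/3$, Jensen's inequality gives
\begin{align*}
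\frac{\Delta(s)}{(1-p)(1-\theta)}
&\le\frac12\Big(\log\lambda-\frac3{2(3m+1+\theta)}\Big)\\
&\le\frac12\Big(\log\lambda-\frac3{6m+2}\Big)+\frac{3\theta}{4(3m+1)^2}.
\end{align*}
Both terms on the right decrease in $m$. Hence
\begin{equation}\label{need}
\Delta(s)\le\alpha(1-p)(1-\theta)\,\nu e^{\beta\theta},
\end{equation}
where $(\nu,\beta)=(0.096,\,1/6)$ for $m=2$, and $(\nu,\beta)=(0.1033,\,0.11)$ for $m\ge3$.

Fix $j\ne i$. The matrix $I-p\omega_i\omega_i'-c_j\omega_j\omega_j'$ is positive semi-definite. Its determinant equals $ph^2-(c_j+p-1)$, so $ph^2\ge c_j+p-1$. There are two possibilities.

(i) If $c_j\le c$, then $\kappa=0$. From $c_j\ge1/(m+1)$ we get $h^2\ge(1-\theta)/(m+1)$.

(ii) If $c_j>c$, then $h^2\ge(1-\theta)/m$. By \eqref{swap},
\[
1-\frac{4\kappa}3\ge1-\frac{2\theta}{3m}\ge e^{-\beta_1\theta},
\]
where $\beta_1=\log(3/2)$ for $m=2$, and $\beta_1=\log(9/7)$ for $m\ge3$. In case (i) we put $\beta_1=0$.

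In both cases $A/(2h)\le M/\sqrt{1-\theta}$, with $M$ as in the table below. Apply \eqref{e1} with $1/\delta=J\big(M/(p\sqrt{1-\theta})\big)$. Since $M/J(M)\le27/35$, we have
\begin{align*}
\frac{1-\theta}{p\delta}
&=\sqrt{1-\theta}\,\Big[M\Big(1+\frac\theta m\Big)^2+\frac{1-\theta}{4M}\Big]\\
&\le J(M)\sqrt{1-\theta}\,\Big[\frac{27}{35}\Big(1+\frac\theta2\Big)^2+\frac8{35}(1-\theta)\Big]\\
&\le J(M)\sqrt{1-\theta}\,e^{0.6\,\theta}.
\end{align*}
Let $\gamma\ge0.6+\beta+\beta_1$. The maximum of $\sqrt{1-\theta}\,e^{\gamma\theta}$ is $e^{\gamma-1/2}/\sqrt{2\gamma}$. Together with \eqref{need}, this gives
\[
\frac{\Delta(s)}{\alpha(1-p)E_{ij}}\le\frac P{0.1366},\qquad
P=\nu\,J(M)\,\frac{e^{\gamma-1/2}}{\sqrt{2\gamma}} .
\]
The values are as follows.
\[
\begin{array}{c|c|c|c|c}
\text{case}&M&J(M)\le&\gamma&P\le\\ \hline
m=2,\ \text{(i)}&\sqrt{27/32}&1.191&0.77&0.121\\
m=2,\ \text{(ii)}&3/4&1.084&1.18&0.134\\
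m\ge3,\ \text{(i)}&8/9&1.171&0.71&0.126\\
m\ge3,\ \text{(ii)}&\sqrt e/2&1.128&0.97&0.134
\end{array}
\]
In every case $P<0.1366$, and \eqref{goal} follows from \eqref{minj}.
\end{proof}

\subsection{The case $m=2$, $\mu=1$}

\begin{proposition}\label{p2}
Inequality \eqref{goal} holds if $m=2$ and $\mu=1$.
\end{proposition}

\begin{proof}
Here $p=c=1/s$ and $2\le s\le3$. We first check that
\begin{equation}\label{need2}
\Delta(s)\le\tau\,c^2(1-c),\qquad
\tau=\begin{cases}0.108,&s\le11/4,\\0.09,&s>11/4.\end{cases}
\end{equation}
For a constant $\tau>0$, the function $g(s)=\tau(s-1)s^{-3}-\Delta(s)$ satisfies $g''\ge1/18$ on $[2,3]$. If $\tau=0.108$, then $g(5/2)>1.6\cdot10^{-4}$ and $|g'(5/2)|<0.0028$. Hence $g\ge g(5/2)-9g'(5/2)^2>0$. If $\tau=0.09$, then $g(11/4)>0.0003$ and $g'(11/4)>0.01$, so $g>0$ on $[11/4,3]$. This proves \eqref{need2}.

Fix $j\ne i$ and apply \eqref{e2} with $\delta=\min\{0.317,\ 1/J(A/(2ch))\}$. By \eqref{minj} and \eqref{need2}, it suffices to show that
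\begin{equation}\label{light}
0.182\,s\,\delta\,(1-1.2\,\kappa)>\tau .
\end{equation}
Suppose that $\delta=0.317$. By \eqref{swap}, $s(1-1.2\,\kappa)\ge s(1-0.6\log(s/2))$. The right side increases on $[2,3]$, so it is at least $2$. The left side of \eqref{light} then exceeds $0.115$.

Otherwise, since $A^2=9/8$ and $c\le1/2$,
\[
s\delta=\frac{2h/A}{1+c^2h^2/A^2}\ge\frac{4\sqrt2}3\,\psi(h),\qquad
\psi(h)=\frac h{1+2h^2/9}.
\]
Thus it is enough that $\psi(h)(1-1.2\,\kappa)$ be at least $0.315$ for $s\le11/4$, and at least $0.263$ for $s>11/4$. By \eqref{swap}, this product is at least
\[
\varphi(h)=\psi(h)\big(1-0.6\log(1+h^2)\big),
\]
and it equals $\psi(h)$ when $c_j\le c$. Both $\psi$ and $\varphi$ increase on $[0,1/\sqrt2]$, because $h\varphi'/\varphi\ge1-0.2-0.53>0$ there. The three cases of Corollary \ref{hbound}(a) now complete the proof, since
\[
\varphi(0.3)>0.278,\qquad \psi(0.335)>0.326,\qquad \varphi(0.355)>0.320 .\qedhere
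\]
\end{proof}

\subsection{The case $m\ge3$, $\mu<m$}

\begin{proposition}\label{p3}
Inequality \eqref{goal} holds if $m\ge3$ and $\mu<m$.
\end{proposition}

\begin{proof}
Let $L$ be a random variable with values $\log m$ and $\log(m+1)$ such that $\E e^L=s$. Then $2\Delta(s)=\log\E e^L-\E L$. Hoeffding's lemma and the inequality $\log\lambda\le\lambda^{1/2}-\lambda^{-1/2}$ give
\[
\Delta(s)\le\frac{(\log\lambda)^2}{16}\le\frac1{16\,m(m+1)} .
\]
If $p\le1/2$, then \eqref{minj} and Lemma \ref{entropy} yield
\[
R_i\ge\frac13\Big(\min_{j\ne i}E_{ij}+H_i\Big)\ge\frac{0.024}{m+1}>\frac1{16\,m(m+1)} .
\]

Now let $p>1/2$. Since $\mu<m$, we have $p\le1-1/m$, and therefore
\[
p^2(1-p)\ge\min\Big(\frac18,\ \frac{(1-1/m)^2}m\Big)\ge\frac3{8m}.
\]
Take $\delta=32p/(17(m+1))\le16/51<0.317$. This choice is admissible in Lemma \ref{edge}, by Corollary \ref{hbound}(b) and the inequality $J(M/p)\le J(M)/p$. Since $\kappa\le\frac12\log(4/3)$, estimate \eqref{e2} gives $E_{ij}\ge0.15\,p\delta$. Hence
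\[
R_i\ge\frac23\cdot0.15\cdot\frac{32}{17}\cdot\frac{p^2(1-p)}{m+1}
\ge\frac{0.07}{m(m+1)}>\frac1{16\,m(m+1)} .\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}
Propositions \ref{p1}--\ref{p3} establish \eqref{goal} whenever $p_i<1$. By \eqref{reduce}, $\Phi(V)\le1$, and equality forces $p_i=1$ for all $i$. Since $V$ is a maximizer, $\Phi\le1$ for every system. In particular, any system with $\Phi=1$ is itself a maximizer.

Let $n=mk+r$ with $m\ge2$, and let $\xi\in G_{n,k}$. Take for $V$ the orthogonal projections of $e_1,\dots,e_n$ onto $\xi$. Then $S(V)=I$ on $\xi$ and $K(V)=2(Q^n\cap\xi)$. The inequality $\Phi(V)\le1$ becomes
\[
\vol_k(Q^n\cap\xi)^2\le m^k\lambda^r=m^{k-r}(m+1)^r .
\]
If equality holds, then all $p_i=1$. By \eqref{frame}, the $\omega_i$ form an orthonormal basis of $\xi$, and $\mu_i=s_i\in\{m,m+1\}$. The $l$-th coordinate of $\omega_i$ is its inner product with the projection of $e_l$. It equals $\pm\mu_i^{-1/2}$ if that projection belongs to the $i$-th class, and $0$ otherwise. Hence $\xi$ is a balanced block subspace.

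For $m=1$ the upper bound is the second inequality in \eqref{ball}. For every $m$, a balanced block subspace has $k-r$ blocks of size $m$ and $r$ blocks of size $m+1$, so it attains the bound. \qed

\section{The Cube and the Ball}

\begin{proof}[Proof of Corollary \ref{corbp}]
The smallest ball $L$ whose $k$-dimensional central sections dominate those of $Q^n$ has radius $(\M(n,k)/b_k)^{1/k}$. Thus
\[
\vol_n(L)=b_n\big(\M(n,k)/b_k\big)^{n/k},
\]
and the criterion in the corollary says exactly that $\vol_n(L)<1$. By \eqref{gain},
\[
\vol_n(L)=\frac{n^{n/2}b_n}{(k^{k/2}b_k)^{n/k}}\ e^{-n\Delta(n/k)} .
\]
If $k$ divides $n$, then $\Delta(n/k)=0$. Moreover, the product of $n/k$ balls of radius $\sqrt k$ in $\R^k$ lies in the ball of radius $\sqrt n$ in $\R^n$. Hence $\vol_n(L)\ge1$. If $k\to\infty$ and $n/k\to s$, then the fraction above is $e^{O(\log n)}$ by Stirling's formula. This gives the last statement.
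\end{proof}

\begin{proof}[Proof of Corollary \ref{cormarg}]
After translating the functions $f_j$, we may assume that the subspace is some $\xi\in G_{n,k}$. The integral is then $\int_\xi\prod_jf_j(\ip{v_j}x)\,dx$, where $v_j$ is the projection of $e_j$ onto $\xi$. Factors with $v_j=0$ are at most $1$ and can be dropped.

As a function of any one of the remaining $f_j$, the integral has the form $\int_\R f_jg$ with $g\ge0$. Its supremum over densities bounded by $1$ therefore equals its supremum over indicators of sets of measure $1$. Applying this to each $j$ in turn, we may assume that all $f_j$ are such indicators.

By the Brascamp-Lieb-Luttinger inequality \cite{BLL}, an integral of this form does not decrease when each $f_j$ is replaced by its symmetric decreasing rearrangement. Here that rearrangement is the indicator of $[-1/2,1/2]$. So the integral is at most $\vol_k(Q^n\cap\xi)$, and Theorem \ref{main} gives both the bound and its sharpness.
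\end{proof}

\end{document}
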